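\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[top=35mm,bottom=35mm,left=30mm,right=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pa}{\partial}

\begin{document}
\title[Almost periodicity of typical solutions]{Almost Periodicity of Typical Small Sobolev Solutions of Schr\"odinger Equations on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

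\begin{abstract}
We prove an abstract KAM theorem for the Cauchy problem of translation invariant Hamiltonian equations on $\T^d$, $d\geq2$. We apply it to the nonlinear Schr\"odinger and Hartree equations with a random convolution potential. Fix a large Sobolev index $s$ and any initial datum of small size $\eps$ in $H^s$. For all potentials outside a set of probability $O(\eps^\gamma)$, the solution is global and almost periodic, and its $H^s$ norm never exceeds $2\eps$. Consequently, for almost every potential, most small initial data have these properties. The nonlinearity may be focusing and energy supercritical. The proof measures Fourier series in $\ell^p$ with $p$ small, and it controls the high frequencies through the linearized equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior, for all times, of small solutions of Hamiltonian partial differential equations on $\T^d=(\R/2\pi\Z)^d$ with $d\geq2$. The main example is the nonlinear Schr\"odinger equation
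\begin{equation}\label{nls}
\ii\pa_tu=-\Delta u+V*u+g(u,\bar u),\qquad x\in\T^d,
\end{equation}
where $g=\pa_{\bar u}G$ and $G$ is real analytic and vanishes to order three at the origin. The convolution is the Fourier multiplier $V_j=v_j\jb j^{-m}$. Here $\jb j=1+|j|$, $m>0$, and the $v_j$ are independent and uniformly distributed in $[-\frac12,\frac12]$. In the variables $u=\sum z_je^{\ii j\cdot x}$, equation \eqref{nls} reads $\dot z_j=-\ii\pa H/\pa\bar z_j$ with
\begin{equation}\label{ham}
H=H_0+P=\sum_{j\in\Z^d}(|j|^2+V_j)z_j\bar z_j+P(z,\bar z).
\end{equation}

Birkhoff normal forms describe small solutions over long but finite times. Bambusi and Gr\'ebert \cite{BG06} proved that, for typical $V$ and $s\geq s_*(r)$, a datum of size $\eps$ in $H^s$ produces a solution of size at most $2\eps$ for $|t|\leq\eps^{-r}$. Liu and Xiang \cite{LX24}, whose paper is the starting point of this one, reduced the threshold to $s_*(r)=O(r)$. By letting $s$ grow like $\ln\frac1\eps$, they reached the time $\exp(c\ln^2\frac1\eps)$ for \eqref{nls}. See \cite{FG13} for analytic data and \cite{BBGI25} for general manifolds. Each step of the normal form costs derivatives, so at fixed $s$ these methods stop at a polynomial time. Some solutions do change their Sobolev norms later on: see \cite{CKSTT,Ch26} for the cubic equation on $\T^2$, and \cite{G14} for that equation with a convolution potential.

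The expectation is that \emph{typical} small solutions are almost periodic and stay small forever, as in the classical KAM theorem; see the introduction of \cite{BGR24}. KAM theory on $\T^d$ provides quasi-periodic solutions \cite{B98,EK10,BB13}, but these are not typical. Tori of full dimension were built on the circle by Bourgain \cite{B05}; see also \cite{P02,BMP21,C24,CGP23}. Cong, Wu and Wu \cite{CWW21} treated $\T^d$, with actions decaying like $e^{-r\ln^\sigma|j|}$, $\sigma>2$, and with a potential adjusted to the torus. Whether a power decay is possible is a question of Kuksin \cite{K04}; for work on it see \cite{BMP23,TL26}. Infinite dimensional tori without external parameters are constructed in \cite{BGR24,BP26}. The closest earlier result is due to Biasco, Corsi, Gentile and Procesi \cite{BCGP24}. They showed that almost periodic solutions have asymptotically full measure for equations on the circle with a convolution potential and Gevrey data. We know of no result of this kind for \eqref{nls} in dimension $d\geq2$.

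We prove such a result in every dimension and in a fixed Sobolev space. Let $s\geq s_*(d,m)$, and let $u_0$ be \emph{any} datum with $\eps=\|u_0\|_{H^s}$ small. Theorem \ref{th41} states that, with probability at least $1-2\eps^\gamma$ in $V$, the solution of \eqref{nls} is global and almost periodic, and
\begin{equation}
\sup_{t\in\R}\|u(t)\|_{H^s}\leq2\eps .
\end{equation}
So the stability time of \cite{BG06,LX24} becomes infinite at a fixed regularity. In return, the exceptional set of potentials depends on the datum. Exchanging the two roles gives a statement about a fixed equation: for almost every $V$, most small data are stable forever, whatever their probability law (Corollary \ref{co41}). When $G$ is focusing or energy supercritical, the conservation laws do not even give the global existence of these solutions.

There are two difficulties. The first is the loss of derivatives. We avoid it by not asking that all small divisors be large. At each step we expand the perturbation in the angles of finitely many modes, and we measure the coefficients in $\ell^p$ with $p$ very small. Dividing by a divisor $\delta$ multiplies the sum of the $p$-th powers by only $\delta^{-p}$. On the other hand, a given harmonic is resonant with conditional probability at most $\delta^{c}$, where $c$ is much larger than $p$. By Markov's inequality the resonant harmonics carry little mass, and they can be left in the perturbation. Small powers play a related role in the fractional moment method for Anderson localization \cite{AM93}. The shrinking domains are those of Arnold \cite{A63}, and modes are opened successively as in \cite{P02,BGR24}.

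The second difficulty is specific to $d\geq2$. Infinitely many pairs of high modes satisfy $|j|=|j'|$ with $j-j'$ fixed, and the nonlinear corrections to their frequencies do not decay. Eliasson and Kuksin \cite{EK10} overcame this by carrying a T\"oplitz--Lipschitz structure through the iteration; see also \cite{PX13}. We use their idea of sorting the high modes by resonant directions, but no such structure enters our norms. Instead, Lemma \ref{le35} compares two high frequencies directly, by means of the linearized equation and a Galilean shift.

The theorem has limits. It uses external parameters, and the threshold $s_*$ is explicit but very large. The nonlinearity is analytic and does not depend on $x$, whereas the finite time results of \cite{BG06,LX24} allow such a dependence.

The paper is arranged as follows.

Section \ref{sec2} fixes the notation and states the abstract result, Theorem \ref{th21}, and its consequence for stability, Corollary \ref{co21}.

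Section \ref{sec3} proves them. Lemmas \ref{le31}--\ref{le33} are estimates for holomorphic functions. Lemmas \ref{le34}--\ref{le36} treat the small divisors. Lemmas \ref{le37} and \ref{le38} solve the homological equation, and Lemma \ref{le39} is the iterative lemma.

Section \ref{sec4} contains the applications to the Schr\"odinger and Hartree equations.

The Appendix collects three elementary lemmas. No result quoted above is used in the proofs.

\section{Statement of abstract results}\label{sec2}

We work with sequences $\zeta=(\zeta_h)$ indexed by $h=(\sigma,j)\in\{\pm1\}\times\Z^d$. We write $z_j=\zeta_{(1,j)}$ and $\bar z_j=\zeta_{(-1,j)}$, and treat these as independent complex variables. The point $\zeta$ is \emph{real} if each $\bar z_j$ is the conjugate of $z_j$. A function is real if it is real at real points. Put
\[
\|\zeta\|_{s,q}=\big\|(\jb j^s\zeta_{(\sigma,j)})\big\|_{\ell^q},\qquad \|\zeta\|=\|\zeta\|_{0,1},
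\]
and let $\ell^q_s$ be the corresponding space. Unless stated otherwise, holomorphy and Lipschitz constants refer to $\|\cdot\|$. We denote by $\zeta^{\geq M}$ the restriction of $\zeta$ to $\jb j\geq M$, and put $\zeta^{<M}=\zeta-\zeta^{\geq M}$.

Hamiltonian vector fields, brackets and rotations are defined by
\[
(X_F)_{(\sigma,j)}=-\ii\sigma\frac{\pa F}{\pa\zeta_{(-\sigma,j)}},\qquad \{G,F\}=dG\cdot X_F,\qquad (R_\theta\zeta)_{(\sigma,j)}=e^{\ii\sigma\theta_j}\zeta_{(\sigma,j)} .
\]
The flow of $\sum\omega_jz_j\bar z_j$ is $R_{-t\omega}$. A function is \emph{translation invariant} if it is invariant under $R_\theta$ for $\theta_j=j\cdot y$, $y\in\R^d$. It is \emph{integrable} if it is invariant under $R_\theta$ for all real $\theta$.

Let $\mathscr V=\prod_j[-\frac12\jb j^{-m},\frac12\jb j^{-m}]$, with the product $\Prob$ of the uniform probability measures. We consider the Hamiltonian \eqref{ham} under two assumptions, for some $R_0,C_0>0$.
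\begin{enumerate}
\item[(H1)] $P$ is real, translation invariant and holomorphic on $\{\|\zeta\|<R_0\}$, and $|P(\zeta)|\leq C_0\|\zeta\|^3$.
\item[(H2)] At real points, the matrix $(\pa_{\bar z_j}\pa_{z_k}P)_{j,k}$ is a sum $W(\zeta)+S(\zeta)$, where $W(\zeta)$ acts on $L^2(\T^d)\simeq\ell^2(\Z^d)$ as multiplication by a real function. The map $\zeta\mapsto W(\zeta)\in L^\infty(\T^d)$ is $C^1$ with bounded derivative. If $\|\zeta\|_{1,1}<R_0$, then
\[
\|\nabla_xW(\zeta)\|_{L^\infty}\leq C_0,\qquad \|S(\zeta)f^{\geq M}\|_{\ell^2}\leq C_0M^{-1}\|f\|_{\ell^2}\quad(M\geq1).
\]
\end{enumerate}
By Lemma \ref{le31} below, $X_P$ is holomorphic near the origin of $\ell^1$. A solution means a mild solution in $\ell^1$. It is uniquely determined by its datum.

\begin{theorem}\label{th21}
Let $d\geq2$ and $m>0$. There are $s_*>0$ and $\gamma\in(0,1)$, depending only on $d$ and $m$, with the following property. Assume (H1) and (H2), and fix $s\geq s_*$ and $q\in\{2,\infty\}$. There is $\eps_*>0$ such that, for every real $\zeta_0$ with
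\[
0<\eps:=\|\zeta_0\|_{s,q}\leq\eps_*,
\]
there is a Borel set $\mathscr G\subset\mathscr V$ with $\Prob(\mathscr G)\geq1-\eps^\gamma$ on which the following holds. For each $V\in\mathscr G$ there are a real point $\zeta_\infty$, a vector $\omega\in\R^{\Z^d}$, and a map $\Phi$ from $\mathcal T=\{R_\theta\zeta_\infty:\theta\in\T^{\Z^d}\}$ into the real points, such that:
\begin{enumerate}[(i)]
\item $\Phi(\zeta_\infty)=\zeta_0$, the map $\Phi-\mathrm{id}$ is $\frac12$-Lipschitz, and
\begin{equation}\label{close}
\sup_{\zeta\in\mathcal T}\|\Phi(\zeta)-\zeta\|_{s,q}\leq\eps^{6/5};
\end{equation}
\item for every $\theta$, the curve $t\mapsto\Phi(R_{\theta-t\omega}\zeta_\infty)$ is a global solution;
\item the $\omega_j$ are rationally independent, and $\sup_j\big|\omega_j-|j|^2-V_j\big|\leq\eps^{1/5}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co21}
For $V\in\mathscr G$, the solution $\zeta(t)$ with datum $\zeta_0$ is global. It is almost periodic in $\ell^q_{s'}$ for every $s'<s$, and for all $t\in\R$,
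\begin{equation}\label{actions}
\|\zeta(t)\|_{s,q}\leq2\eps,\qquad \big\|\big(|\zeta_h(t)|-|\zeta_h(0)|\big)_h\big\|_{s,q}\leq2\eps^{6/5}.
\end{equation}
\end{corollary}

\begin{remark}\label{re21}
No lower bound on the components of $\zeta_0$ is required. If no component of $\zeta_\infty$ vanishes, then $\theta\mapsto\Phi(R_\theta\zeta_\infty)$ is a continuous injection of $\T^{\Z^d}$. Its image is then an invariant torus of full dimension, in which every orbit is dense.
\end{remark}

\section{Proof of the KAM theorem and its corollary}\label{sec3}

Throughout, $C$ denotes constants depending only on $d,m,s,P$.

Let $\Lambda\subset\Z^d$ be finite. We split $\zeta=\zeta^\Lambda+\zeta^\perp$ into its \emph{low} modes, $j\in\Lambda$, and its \emph{high} modes, $j\notin\Lambda$. For $c$ supported in $\Lambda$, let
\[
\D_\Lambda(c,r)=\{R_\theta(c+w):\ \theta\in\T^\Lambda,\ \|w\|<r\}.
\]
We write $\D(r)$ when $\Lambda$ and $c$ are fixed. This set is invariant under all real rotations and under $\zeta\mapsto\zeta^\Lambda+t\zeta^\perp$ for $|t|\leq1$. Its points satisfy $\|\zeta^\perp\|<r$, and its $r'$-neighborhood lies in $\D(r+r')$.

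For $\kappa\in\Z^\Lambda$, put $|\kappa|=\sum|\kappa_j|$ and
\[
G_\kappa(\zeta)=(2\pi)^{-|\Lambda|}\int_{\T^\Lambda}G(R_\theta\zeta)e^{-\ii\kappa\cdot\theta}\,d\theta .
\]
Suppose that $G$ is translation invariant. A monomial $\zeta_{h_1}\cdots\zeta_{h_l}$ in the high variables, $h_i=(\sigma_i,j_i)$, can occur in the Taylor series of $G_\kappa$ at $\zeta^\Lambda$ only if
\begin{equation}\label{mom}
\sum_{j\in\Lambda}\kappa_j\,j+\sigma_1j_1+\dots+\sigma_lj_l=0 .
\end{equation}
Because of this, a bound on a function gives a bound on its vector field.

\begin{lemma}\label{le31}
If $G$ is holomorphic and translation invariant on $\D(r)$, then
\[
\sup_{\D(r/10)}\|X_{G_\kappa}\|\leq C(1+|\Lambda|)\,r^{-1}\sup_{\D(r)}|G_\kappa| .
\]
\end{lemma}

\begin{proof}
Normalize the supremum on the right to be $1$, and let $\zeta\in\D(r/10)$. Cauchy's estimate bounds each of the $2|\Lambda|$ low components by $(0.9r)^{-1}$. It also gives
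\[
|\pa_{h_1}\cdots\pa_{h_l}G_\kappa(\zeta^\Lambda)|\leq(l/0.9r)^l .
\]
Given $h_1,\dots,h_{l-1}$, condition \eqref{mom} leaves at most two choices for $h_l$. So the sum of the moduli of the high components is at most
\[
\sum_{l\geq1}\frac{2}{(l-1)!}\Big(\frac l{0.9r}\Big)^l\Big(\frac r{10}\Big)^{l-1}\leq\frac Cr .\qedhere
\]
\end{proof}

Cauchy's estimate now bounds $DX_{G_\kappa}$ as an operator on $\ell^1$, on a smaller domain. Up to a permutation of rows and factors $\pm\ii$, this operator is the Hessian, which is symmetric. By Schur's test, \emph{the same bound holds on $\ell^2$ and on $\ell^\infty$}.

\begin{lemma}\label{le32}
Let $Z$ be holomorphic and integrable on $\D(r)$. There are holomorphic integrable functions $\nu_j$, the \emph{frequencies} of $Z$, such that $\pa_{\bar z_j}Z=z_j\nu_j$ and $\pa_{z_j}Z=\bar z_j\nu_j$. They satisfy
\[
\sup_j\sup_{\D(r/2)}|\nu_j|\leq32r^{-2}\sup_{\D(r)}|Z| .
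\]
\end{lemma}

\begin{proof}
Invariance gives $z_j\pa_{z_j}Z=\bar z_j\pa_{\bar z_j}Z$. So $\pa_{\bar z_j}Z$ vanishes on $\{z_j=0\}$ and is divisible by $z_j$. This defines $\nu_j$.

On $\D(3r/4)$ we have $|z_j\nu_j|\leq4r^{-1}\sup|Z|$, which proves the bound at points where $|z_j|\geq r/8$. At the other points of $\D(r/2)$, apply the maximum principle in the variable $z_j$ on a circle of radius $r/4$.
\end{proof}

The next lemma is used to enlarge the set of low modes.

\begin{lemma}\label{le33}
Let $\Lambda\subset\Lambda'$. Let $c'-c$ be supported in $\Lambda'\setminus\Lambda$, with $\|c'-c\|\leq r'$ and $2r'<r$. If $G$ is holomorphic on $\D_\Lambda(c,r)$, then for $\kappa\in\Z^\Lambda$ and $\kappa'\in\Z^{\Lambda'\setminus\Lambda}$,
\[
\sup_{\D_{\Lambda'}(c',r')}|G_{(\kappa,\kappa')}|\leq\Big(\frac{2r'}r\Big)^{|\kappa'|}\sup_{\D_\Lambda(c,r)}|G_\kappa| .
\]
\end{lemma}

\begin{proof}
We have $\D_{\Lambda'}(c',r')\subset\D_\Lambda(c,2r')$. Let $\theta$ be complex and supported in $\Lambda'\setminus\Lambda$, with $|\mathrm{Im}\,\theta_j|\leq\ln(r/2r')$. Then $R_\theta$ maps $\D_\Lambda(c,2r')$ into $\D_\Lambda(c,r)$. Now shift the contours in the integral over $\T^{\Lambda'\setminus\Lambda}$.
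\end{proof}

We now fix the constants:
\begin{gather}
\lambda=8+\frac2m,\qquad E=\lambda\big(2d(d+1)+1\big),\qquad A=\frac{E^{2d+1}}\lambda,\qquad B=8A,\notag\\
p=\frac1{1000AB},\qquad s_*=d+1+\frac{30B(d+m)}p,\qquad\gamma=\frac{Bp}2 .\label{const}
\end{gather}
Define $\rho_0$ by $\rho_0^{1.1}=\eps$. For $n\geq0$, put
\begin{gather*}
\rho_{n+1}=\rho_n^B,\qquad\delta_n=\rho_n^{1/100},\qquad\tau_n=\delta_n^{2/B},\qquad\eta_n=\sum_{k<n}\rho_k^{0.24},\\
\alpha_n=1+2^{-n},\qquad K_n=3B\,2^{n+1}\ln\frac1{\rho_n}.
\end{gather*}
For $n\geq-1$, put
\[
N_n=\big(\eps\rho_{n+1}^{-1.1}\big)^{1/(s-d-1)},\qquad\Lambda_n=\{j:\jb j<N_n\}.
\]
Thus $\tau_{n+1}=\delta_n^2$, $\Lambda_{-1}=\emptyset$ and $0\in\Lambda_0$. For $s\geq s_*$, $n\geq0$ and small $\eps$,
\begin{equation}\label{sizes}
N_n^{d+m}\leq\rho_n^{-p/27},\qquad|\Lambda_n|\leq C\rho_n^{-p/27},\qquad K_n\leq6B\ln^2\frac1{\rho_n}.
\end{equation}
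By Lemma \ref{le1} in the Appendix,
\begin{equation}\label{tail}
\|\zeta\|_{s,q}\leq2\eps\quad\Longrightarrow\quad\|\zeta^{\geq N_n}\|\leq C\rho_{n+1}^{1.1}\qquad(n\geq-1).
\end{equation}
Below we often absorb constants and powers of $K_n$ into a small power of $\rho_n$. This is possible for all $n$ at once when $\eps_*$ is small.

Bisect each factor of $\mathscr V$ repeatedly until the pieces have length at most $\tau_n$. A product of such pieces is a \emph{cell of stage $n$}. There are finitely many of them, and these partitions of $\mathscr V$ are nested. The side of a cell in the direction $j\in\Lambda_n$ has length at least $\frac12\tau_nN_n^{-m}$.

Let $\cC$ be a cell of stage $n$, and let $\mathcal O$ be its $\tau_n$-neighborhood in the complex space $\ell^\infty$. A \emph{normal form of stage $n$} on $\cC$ consists of a point $\zeta_n(V)$, a map $\Phi_n$, and functions $Z_n,P_n$. They are holomorphic in $V\in\mathcal O$ and in
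\[
\zeta\in\D_n:=\D_{\Lambda_n}(c_n,\rho_n),\qquad c_n=\zeta_n^{<N_n}.
\]
They are real for real $V$, and they satisfy the following conditions for all $V\in\mathcal O$.
\begin{enumerate}[(a)]
\item $\|\zeta_n\|_{s,q}\leq2\eps$ and $\Phi_n(\zeta_n)=\zeta_0$. The map $\Phi_n:\D_n\to\D_0$ is symplectic, and it is holomorphic from $\D_n\cap\ell^1_2$ to $\ell^1_2$. The map $\Phi_n-\mathrm{id}$ is $\eta_n$-Lipschitz, and
\[
\|\Phi_n(\zeta)-\zeta\|_{s,q}\leq\eta_n(\eps+\|\zeta\|_{s,q}).
\]
\item $H\circ\Phi_n=H_0+Z_n+P_n$ on $\D_n\cap\ell^1_2$, where $Z_n$ is integrable and $P_n$ is translation invariant.
\item The frequencies $\nu^n_j$ of $Z_n$ satisfy $|\nu^n_j(\zeta)-\nu^n_j(c_n)|\leq\rho_n^{1/2}$ on $\D_n$. Put
\[
\mu^n_j(V)=V_j+\nu^n_j(c_n),\qquad\omega^n_j=|j|^2+\mu^n_j .
\]
The map $V\mapsto\mu^n(V)-V\in\ell^\infty$ and its derivative are bounded by $\eta_n$.
\item There is a sequence $b=(b_\kappa)_{\kappa\in\Z^{\Lambda_n}}$, \emph{independent of $V\in\mathcal O$}, such that
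\[
\sup_{\D_n}|(P_n)_\kappa|\leq\rho_n^2b_\kappa,\qquad |b|_n:=\Big(\sum_\kappa\big(b_\kappa e^{\alpha_n|\kappa|}\big)^p\Big)^{1/p}\leq\rho_n^{1/2}.
\]
\end{enumerate}
The quasi-norm in (d) satisfies
\[
\sum b_\kappa\leq|b|_n,\qquad |b+b'|_n^p\leq|b|_n^p+|b'|_n^p,\qquad |b*b'|_n\leq|b|_n|b'|_n .
\]

Until the end of Lemma \ref{le39}, we fix such a normal form. We drop the index $n$ from $\rho,\delta,\tau,\eta,\alpha,K,N,\Lambda,c,\nu,\mu,\omega$, and we write $\D(r)=\D_\Lambda(c,r)$. The first three lemmas concern real $V\in\cC$.

\begin{lemma}\label{le34}
Let $\zeta\in\D(\rho/10)\cap\ell^1_2$ satisfy $\nu(\zeta)=\nu(c)$. Then $U(t)=\Phi_n(R_{-t\omega}\zeta)$ satisfies $\|\dot U-X_H(U)\|\leq\rho^{1.45}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
The curve $y(t)=R_{-t\omega}\zeta$ solves $\dot y=X_{H_0+Z_n}(y)$. Since $\Phi_n$ is symplectic,
\[
\dot U-X_H(U)=-D\Phi_n(y)X_{P_n}(y).
\]
By Lemma \ref{le31}, (d) and \eqref{sizes}, the norm of this vector is at most $C|\Lambda|\rho^{3/2}\leq\rho^{1.45}$.
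\end{proof}

We write $j\sim_L\tilde j$ if $|j|,|\tilde j|>L$ and every $k\in\Z^d$ with $|k|\leq L$ satisfies
\[
k\cdot j=k\cdot\tilde j\qquad\text{or}\qquad\min(|k\cdot j|,|k\cdot\tilde j|)>L .
\]

\begin{lemma}\label{le35}
Let $\delta^{-1/A}\leq L\leq\delta^{-\lambda}$. If $j,\tilde j\notin\Lambda$ and $j\sim_L\tilde j$, then $|\mu_j-\mu_{\tilde j}|\leq L^{-1/\lambda}$.
\end{lemma}

\begin{proof}
Put $T=L^{1/\lambda}\leq\delta^{-1}$, and let $0\leq t\leq T$. In this proof, $o(1)$ denotes a quantity which tends to $0$ with $\eps$, uniformly in everything else. Scalar products are taken in $\ell^2(\Z^d)$ and are linear in the first argument.

Let $U(t)=\Phi_n(R_{-t\omega}c)$. By (a) and Lemma \ref{le34}, $\|U\|_{2,1}\leq C\eps$ and $\|\dot U\|\leq C$. Put $W=W(U(t))$, $S=S(U(t))$ and $\mathcal B=(\pa_{\bar z_i}\pa_{\bar z_k}P(U(t)))_{i,k}$. By (H2), the functions $W$, $\pa_tW$ and $\nabla_xW$ are bounded. By Lemma \ref{le31} with $\Lambda=\emptyset$ and the remark after it, $\mathcal B$ and $\pa_t\mathcal B$ are bounded on $\ell^2$.

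\emph{Step 1: a test solution.} Let $\mathcal H=\mathrm{diag}(|k|^2+V_k)$. Let $\chi$ solve $\dot\chi=-\ii(\mathcal H+W)\chi$ with $\chi(0)=e_j$, the $j$-th basis vector. The shifted sequence $\psi_k=e^{\ii|j|^2t}\chi_{j+k}$ solves
\[
\dot\psi=-\ii(\Gamma+W)\psi,\qquad\psi(0)=e_0,\qquad\Gamma=\mathrm{diag}(|k|^2+2k\cdot j+V_{j+k}).
\]
This evolution is unitary. Differentiating the equation in $t$ and in $x$ produces the bounded source terms $(\pa_tW)\psi$ and $(\nabla_xW)\psi$. Since $\Gamma e_0=V_je_0$, we obtain
\begin{equation}\label{psi}
\|\psi\|_{\ell^2}=1,\qquad\|\dot\psi\|_{\ell^2}+\|\Gamma\psi\|_{\ell^2}+\big\||k|\psi\big\|_{\ell^2}\leq CT .
\end{equation}

\emph{Step 2: the test solution has frequency $\mu_j$.} The function $\xi\mapsto\nu(c+\xi e_{(1,j)})$ is holomorphic. It is invariant under $\xi\mapsto e^{\ii\theta}\xi$, because $j\notin\Lambda$. Hence it is constant, and Lemma \ref{le34} applies to $c+\xi e_{(1,j)}$ for $|\xi|<\rho/10$.

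Differentiate at $\xi=0$ and use Cauchy's estimate. This gives a curve $v(t)$ with
\[
\|v-e^{-\ii\omega_jt}e_{(1,j)}\|\leq\eta=o(1),\qquad\|\dot v-DX_H(U)v\|\leq\rho^{2/5}.
\]
The two components $v^\pm=(v_{(\pm1,k)})_k$ therefore satisfy, in $\ell^2$,
\[
\dot v^+=-\ii(\mathcal H+W+S)v^+-\ii\mathcal Bv^-+O(\rho^{2/5}),\qquad\dot v^-=\ii|k|^2v^-+O(1).
\]
The operator $S$ is self-adjoint. So, with $f=\mathcal B^*\chi$,
\begin{equation}\label{pair}
\frac d{dt}\jb{v^+,\chi}=-\ii\jb{v^+,S\chi}-\ii\jb{v^-,f}+O(\rho^{2/5}).
\end{equation}
By \eqref{psi}, $\|\chi^{<L/2}\|_{\ell^2}\leq CT/L$. Hence (H2) gives $\|S\chi\|_{\ell^2}\leq CT/L$.

The second term in \eqref{pair} oscillates. Put $\tilde f_k=f_k/(|j|^2+|k|^2)$. By \eqref{psi}, the derivative of $e^{\ii|j|^2t}f$ is $O(T)$. Therefore
\[
\frac d{dt}\jb{v^-,\tilde f}=\ii\jb{v^-,f}+O(TL^{-2}),\qquad\jb{v^-,\tilde f}=O(L^{-2}).
\]
Integrating \eqref{pair}, we see that $\jb{v^+,\chi}$ changes by $O(T^2/L+T\rho^{2/5})=o(1)$. Its initial value is $1+o(1)$. Hence $\jb{e^{-\ii\omega_jt}e_j,\chi}=1+o(1)$. As $\chi$ is a unit vector, this means that
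\begin{equation}\label{floq}
\|\psi(t)-e^{-\ii\mu_jt}e_0\|_{\ell^2}=o(1).
\end{equation}

\emph{Step 3: comparison.} Define $\tilde\psi$ and $\tilde\Gamma$ in the same way for $\tilde j$. The operator $W$ is the same in both equations, so
\[
\frac d{dt}\jb{\psi,\tilde\psi}=-\ii\sum_k(\Gamma_k-\tilde\Gamma_k)\psi_k\overline{\tilde\psi_k}.
\]
We split the sum into three parts.
\begin{itemize}
\item The terms with $|k|>\frac12L^{1/2}$ contribute $O(T^2L^{-1/2})$, by \eqref{psi}.
\item If $|k|\leq\frac12L^{1/2}$ and $k\cdot j=k\cdot\tilde j$, then $\Gamma_k-\tilde\Gamma_k=V_{j+k}-V_{\tilde j+k}=O(L^{-m})$.
\item For the remaining $k$ we have $|\Gamma_k|,|\tilde\Gamma_k|\geq L$, so $|\Gamma_k-\tilde\Gamma_k|\leq2|\Gamma_k||\tilde\Gamma_k|/L$. These terms contribute $O(T^2/L)$.
\end{itemize}
By the choice of $\lambda$, we have $T^3L^{-1/2}+TL^{-m}=o(1)$. Hence $\jb{\psi,\tilde\psi}=1+o(1)$. Together with \eqref{floq}, this gives $|e^{-\ii(\mu_j-\mu_{\tilde j})t}-1|\leq\frac12$ on all of $[0,T]$. It follows that $|\mu_j-\mu_{\tilde j}|\leq1/T$.
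\end{proof}

For $\kappa\in\Z^\Lambda$ and $V\in\cC$, define
\[
\mathfrak d_\kappa(V)=\inf\big\{\mathrm{dist}(\kappa\cdot\mu+\sigma\mu_j+\sigma'\mu_{j'},\Z):\ \sigma,\sigma'\in\{0,\pm1\},\ j,j'\notin\Lambda\big\}.
\]

\begin{lemma}\label{le36}
If $0<|\kappa|\leq K$, then $\Prob(\mathfrak d_\kappa<3\delta\mid\cC)\leq\rho^{5Bp}$.
\end{lemma}

\begin{proof}
First fix $\sigma,\sigma',j,j'$, and put $\phi(V)=\kappa\cdot\mu+\sigma\mu_j+\sigma'\mu_{j'}$. By (c), $|\phi|\leq K+2$. Also by (c), the derivative of $\phi$ in the direction $(\mathrm{sign}\,\kappa_i)_i$ is at least $|\kappa|-\eta(|\kappa|+2)\geq\frac12$. So, on each line in this direction, the parameters for which $\mathrm{dist}(\phi,\Z)<t$ have measure at most $CKt$. Lemma \ref{le2} in the Appendix gives
\begin{equation}\label{one}
\Prob\big(\mathrm{dist}(\phi,\Z)<t\mid\cC\big)\leq CK^2N^m\tau^{-1}t .
\end{equation}

Now put $L_0=\delta^{-1/A}=\rho^{-10Bp}$ and $L_i=L_0^{E^i}$. Then $L_{2d+1}=\delta^{-\lambda}$ and $\tau=L_0^{-1/4}$. Apply Lemma \ref{le3} in the Appendix to the set of high modes. It provides sets $\mathcal J_0,\dots,\mathcal J_{2d}$, which do not depend on $V$.

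For any pair $j,j'$ of high modes there are $i$ and $\tilde j,\tilde j'\in\mathcal J_i$ such that, by Lemma \ref{le35},
\[
|\mu_j-\mu_{\tilde j}|,\ |\mu_{j'}-\mu_{\tilde j'}|\leq L_{i+1}^{-1/\lambda}\qquad\text{for all }V\in\cC .
\]
Note that $\delta\leq L_{i+1}^{-1/\lambda}=L_i^{-2d(d+1)-1}$. So $\mathfrak d_\kappa<3\delta$ implies one of the events \eqref{one}, with both indices in some $\mathcal J_i$ and with $t=5L_{i+1}^{-1/\lambda}$. By \eqref{sizes}, the total probability of these events is at most
\[
CK^2N^mL_0^{1/4}\sum_{i=0}^{2d}L_i^{2d(d+1)}L_i^{-2d(d+1)-1}\leq L_0^{-1/2}=\rho^{5Bp}.\qedhere
\]
\end{proof}

Next we construct a majorant for all the terms created during one step. It is important that this majorant is chosen before we know which harmonics are resonant. Iterate the map $\beta\mapsto b+\rho^{-1/4}\beta*\beta$, starting from $0$. The iterates increase, and they satisfy $|\beta|_n^p\leq2\rho^{p/2}$ because $4\rho^{p/4}\leq1$. Their limit $\beta$ depends only on $\cC$, and
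\begin{equation}\label{beta}
b\leq\beta,\qquad\beta*\beta\leq\rho^{1/4}\beta,\qquad|\beta|_n^p\leq2\rho^{p/2}.
\end{equation}

Let $\cC'\subset\cC$ be a cell of stage $n+1$. Let $\mathcal K$ be the set of $\kappa$ with $0<|\kappa|\leq K$ such that $\mathfrak d_\kappa<2\delta$ at some point of $\cC'$. Let $\mathcal N$ be the set of the other $\kappa$ with $0<|\kappa|\leq K$. Both sets are symmetric under $\kappa\mapsto-\kappa$. We call $\cC'$ \emph{good} if
\begin{equation}\label{good}
\sum_{\kappa\in\mathcal K}\big(\beta_\kappa e^{\alpha|\kappa|}\big)^p\leq\rho^{3Bp}.
\end{equation}
Since $\tau_{n+1}=\delta^2$, each $\kappa\in\mathcal K$ satisfies $\mathfrak d_\kappa<3\delta$ on all of $\cC'$. By Lemma \ref{le36} and \eqref{beta}, the mean over $\cC$ of the left side of \eqref{good} is at most $\rho^{5Bp}$. Markov's inequality gives
\begin{equation}\label{markov}
\Prob(\text{the cell of stage $n+1$ is not good}\mid\cC)\leq\rho^{Bp}.
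\end{equation}

Fix a good cell $\cC'$. From now on $V$ ranges over its complex $2\tau_{n+1}$-neighborhood, which lies in $\mathcal O$. The numbers $|j|^2$ are integers, so (c) gives
\begin{equation}\label{div}
|\kappa\cdot\omega+\sigma\omega_j+\sigma'\omega_{j'}|\geq\delta\qquad(\kappa\in\mathcal N,\ \sigma,\sigma'\in\{0,\pm1\},\ j,j'\notin\Lambda).
\end{equation}
Let $[G]_r$ be the least constant such that
\[
\sup_{\D(r)}|G_\kappa|\leq[G]_r\,\rho^2\beta_\kappa\qquad\text{for all }\kappa\text{ and }V .
\]

Let $JG$ be the Taylor polynomial of $G$ of degree two in the high variables. For translation invariant $G$, we use \eqref{mom} and $0\in\Lambda$. They show that, apart from a term of degree zero, $JG_0$ contains only the monomials $z_j\bar z_j$, $z_jz_{-j}$ and $\bar z_j\bar z_{-j}$. Let $G^\natural$ be the average of $JG_0$ over the common rotation of all high modes. It is integrable. Define the projection
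\[
\Pi G=JG_0-G^\natural+\sum_{\kappa\in\mathcal N}JG_\kappa .
\]
Cauchy's estimate for $t\mapsto G_\kappa(\zeta^\Lambda+t\zeta^\perp)$ gives $[JG]_r\leq3[G]_r$ and $[\Pi G]_r\leq6[G]_r$.

Finally, write $H_0+Z_n=Q+Y$ with $Q=\sum\omega_jz_j\bar z_j$, and put
\[
I=\lceil18B\rceil,\qquad\rho_*=100^{-I}\rho .
\]

\begin{lemma}\label{le37}
Let $\rho_*\leq r\leq\rho$. Let $G$ be real and translation invariant, with $[G]_r\leq20$. There is a real translation invariant function $F$ such that
\begin{equation}\label{XF}
\|X_F\|\leq\rho^{7/5},\qquad\|DX_F\|_{\ell^q\to\ell^q}\leq\rho^{2/5}\qquad\text{on }\D(r/30).
\end{equation}
Its flow $\varphi^t$, $|t|\leq1$, maps $\D(r/100)$ into $\D(r/50)$, and
\[
(Q+Y+G)\circ\varphi^1=Q+Y+G-\Pi G+\mathcal E,\qquad[\mathcal E]_{r/100}\leq\rho^{1/5}[\Pi G]_r .
\]
\end{lemma}

\begin{proof}
Put $\mathfrak e=[\Pi G]_r\leq120$. The function $\Pi G$ is a sum of terms $g(\zeta^\Lambda)\zeta_{h_1}\cdots\zeta_{h_l}$, where $l\leq2$, the $h_i$ are high, and $g=g_\kappa$ for some $\kappa$. Define $F$ by multiplying each such term by
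\[
\ii\,\big(\kappa\cdot\omega+\sigma_1\omega_{j_1}+\dots+\sigma_l\omega_{j_l}\big)^{-1}.
\]
Then $\{Q,F\}=-\Pi G$. All the divisors have modulus at least $\delta$. This is \eqref{div} when $\kappa\neq0$. When $\kappa=0$, it follows from $|\omega_j+\omega_{-j}|\geq\frac12$ for $j\neq0$.

On $\D(r/2)$, the coefficients $g$ of order $l$ are bounded by $Cr^{-l}\mathfrak e\rho^2\beta_\kappa$, and $\|\zeta^\perp\|<r/2$. Hence $[F]_{r/2}\leq C\delta^{-1}\mathfrak e$. Lemma \ref{le31} and \eqref{sizes} now give
\begin{equation}\label{XFk}
\sup_{\D(r/20)}\|X_{F_\kappa}\|\leq C\rho^{0.98}\mathfrak e\,\beta_\kappa .
\end{equation}
Summing over $\kappa$, and using the remark after Lemma \ref{le31}, we get \eqref{XF} and the assertion about the flow.

By \eqref{mom}, as a function of the high variables, $F$ is a banded quadratic form with bounded coefficients, plus terms in finitely many variables. So $X_F$ and its flow are also holomorphic in $\ell^1_2$ and in $\ell^q_s$, and the flow is symplectic. In particular, on $\ell^1_2$ we may integrate $\frac d{dt}Q\circ\varphi^t=-(\Pi G)\circ\varphi^t$. With $\mathrm{ad}=\{\cdot,F\}$, this gives
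\begin{equation}\label{err}
\mathcal E=\sum_{k\geq1}\frac{\mathrm{ad}^kG}{k!}-\sum_{k\geq1}\frac{\mathrm{ad}^k\,\Pi G}{(k+1)!}+\sum_{k\geq0}\frac{\mathrm{ad}^k\{Y,F\}}{(k+1)!}.
\end{equation}

The component $\kappa$ of $\mathrm{ad}\,G'$ is $\sum_{\kappa'+\kappa''=\kappa}dG'_{\kappa'}\cdot X_{F_{\kappa''}}$. Apply Cauchy's estimate $k$ times, losing the radius $r/(25k)$ each time. By \eqref{XFk}, \eqref{beta} and $k^k\leq e^kk!$, every $G'$ satisfies
\begin{equation}\label{lie}
\frac1{k!}[\mathrm{ad}^kG']_{r/100}\leq\big(C\rho^{0.23}\mathfrak e\big)^k[G']_{r/20}.
\end{equation}

It remains to bound $\{Y,F\}$. Write $\tilde\nu_j=\nu_j(\zeta)-\nu_j(c)$. Then $(X_Y)_{(\sigma,j)}=-\ii\sigma\tilde\nu_j\zeta_{(\sigma,j)}$, so
\[
\{Y,F\}_\kappa=\ii\sum_{j\in\Lambda}\kappa_j\tilde\nu_jF_\kappa+\ii\sum_{h=(\sigma,j),\ j\notin\Lambda}\sigma\tilde\nu_j\,\zeta_h\,\pa_hF_\kappa .
\]
By (c), $[\{Y,F\}]_{r/20}\leq CK\rho^{1/2}\delta^{-1}\mathfrak e$. Inserting this bound and \eqref{lie} into \eqref{err} completes the proof.
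\end{proof}

All the estimates so far were in $\ell^1$. The next lemma recovers the regularity of the datum.

\begin{lemma}\label{le38}
On $\D(r/50)$, the function $F$ of Lemma \ref{le37} satisfies
\[
\|X_F(\zeta)\|_{s,q}\leq\rho^{1/4}(\eps+\|\zeta\|_{s,q}).
\]
\end{lemma}

\begin{proof}
Each term $F'$ of $F$ satisfies $F'\circ R_\theta=e^{\ii\mathbf k\cdot\theta}F'$ for all $\theta$, with some integer vector $\mathbf k$ such that $|\mathbf k|\leq K+2$ and $\sum\mathbf k_i\,i=0$.

Suppose that $\zeta$ is supported in $\jb i<M$, and that $\pa_{(\sigma,j)}F'(\zeta)\neq0$ for some $\jb j\geq M$. Rotations of the modes $\jb i\geq M$ fix $\zeta$. So $\mathbf k_j=\sigma$, and $\mathbf k_i=0$ for all the other $\jb i\geq M$. It follows that $\jb j<(K+2)M$. Thus $X_F(\zeta)$ is supported in $\jb j<(K+2)M$.

Now let $\zeta\in\D(r/50)$ and $M\geq N_{n-1}$. By \eqref{tail}, $\|c^{\geq M}\|\leq C\rho^{1.1}$. So the segment from $\zeta^{<M}$ to $\zeta$ lies in $\D(r/30)$. The support property and \eqref{XF} give
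\[
\big\|X_F(\zeta)^{\geq(K+2)M}\big\|_{0,q}\leq\big\|X_F(\zeta)-X_F(\zeta^{<M})\big\|_{0,q}\leq\rho^{2/5}\|\zeta^{\geq M}\|_{0,q}.
\]
By Lemma \ref{le1} in the Appendix,
\[
\|X_F(\zeta)\|_{s,q}\leq(K+2)^s\big(\rho^{7/5}N_{n-1}^s+\rho^{2/5}\|\zeta\|_{s,q}\big).
\]
Finally, $N_{n-1}^s=\eps\rho^{-1.1}N_{n-1}^{d+1}\leq\eps\rho^{-1.11}$, and $(K+2)^s\leq\rho^{-0.01}$.
\end{proof}

\begin{lemma}[Iterative Lemma]\label{le39}
Every good cell $\cC'\subset\cC$ carries a normal form of stage $n+1$. It satisfies $\Phi_{n+1}=\Phi_n\circ\varphi$, where $\varphi:\D_{n+1}\to\D_n$ and
\begin{equation}\label{incr}
\sup_{\D_{n+1}}\|\varphi-\mathrm{id}\|+\|\zeta_{n+1}-\zeta_n\|\leq C\rho_n^{7/5},\qquad\|\mu^{n+1}-\mu^n\|_{\ell^\infty}\leq C\rho_n^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho'=\rho_{n+1}=\rho^B$ and $\tilde\rho=(\rho')^{0.9}$.

\emph{1) The transformation.} Start from $G^{(0)}=P_n$, for which $[G^{(0)}]_\rho\leq1$. Apply Lemma \ref{le37} $I$ times, with the radii $r_i=100^{-i}\rho$. Let $\mathfrak e_i=[\Pi G^{(i)}]_{r_i}$. Since $\Pi G^{(i+1)}=\Pi\mathcal E$, we have
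\[
\mathfrak e_0\leq6,\qquad\mathfrak e_{i+1}\leq\rho^{1/6}\mathfrak e_i,\qquad[G^{(i+1)}]_{r_{i+1}}\leq[G^{(i)}]_{r_i}+2\mathfrak e_i .
\]
So the hypothesis $[G^{(i)}]_{r_i}\leq20$ holds at every step.

Let $\varphi:\D(\rho_*)\to\D(\rho)$ be the composition of the $I$ time-one maps, and let $G=G^{(I)}$. Then
\begin{equation}\label{after}
H\circ\Phi_n\circ\varphi=H_0+Z_n+G,\qquad[G]_{\rho_*}\leq20,\qquad[\Pi G]_{\rho_*}\leq6\rho^{3B}.
\end{equation}
By \eqref{XF}, Lemma \ref{le38} and Gronwall's inequality, on $\D(\rho_*)$ we have
\begin{equation}\label{phi}
\|\varphi(\zeta)-\zeta\|\leq C\rho^{7/5},\qquad\|\varphi(\zeta)-\zeta\|_{s,q}\leq C\rho^{1/4}(\eps+\|\zeta\|_{s,q}).
\end{equation}

By \eqref{tail}, $\|\zeta_n-c\|\leq\rho'$. So we can run the $I$ flows backward from $\zeta_n$. This defines a point $\zeta_{n+1}\in\ell^q_s$ with $\varphi(\zeta_{n+1})=\zeta_n$ and $\|\zeta_{n+1}-\zeta_n\|\leq C\rho^{7/5}$.

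By \eqref{phi}, the map $\Phi_{n+1}=\Phi_n\circ\varphi$ satisfies the last inequality of (a), with $\eta_{n+1}$, on $\D(\rho_*)$. Applying that inequality at $\zeta_{n+1}$ gives $\|\zeta_{n+1}\|_{s,q}\leq2\eps$.

Put $\tilde c=\zeta_{n+1}^{<N_n}$ and $\tilde\D=\D_\Lambda(\tilde c,\tilde\rho)$. By \eqref{tail}, $\|c_{n+1}-\tilde c\|\leq\rho'$. Hence
\[
\D_{n+1}\subset\tilde\D\subset\D(\rho_*/4).
\]
On $\D_{n+1}$, the map $\varphi-\mathrm{id}$ is $C\rho^{2/5}$-Lipschitz. To see this, use Cauchy's estimate for pairs of points at distance less than $\rho_*/4$, and \eqref{phi} for the other pairs. This proves (a).

\emph{2) The integrable part.} Put $Z_{n+1}=Z_n+G^\natural$ and $P_{n+1}=G-G^\natural$. Then (b) holds.

We have $|G^\natural|\leq C\rho^{5/2}$ on $\D(\rho_*)$. By Lemma \ref{le32} and (c),
\[
|\nu_j^{n+1}(\zeta)-\nu_j^n(c)|\leq C\rho^{1/2}\qquad\text{on }\D(\rho_*/2).
\]
This gives the second estimate in \eqref{incr}. By Cauchy's estimate and rotation invariance, it also gives
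\[
|\nu^{n+1}_j(\zeta)-\nu^{n+1}_j(c_{n+1})|\leq C\rho^{-1/2}\rho'\leq(\rho')^{1/2}\qquad\text{on }\D_{n+1}.
\]
The bound on $\mu^{n+1}-\mu^n$ holds on the $2\tau_{n+1}$-neighborhood of $\cC'$. So, on the $\tau_{n+1}$-neighborhood, its derivative in $V$ is at most $C\rho^{1/2}\delta^{-2}\leq\rho^{0.24}$. This proves (c).

\emph{3) The remainder.} We have
\[
P_{n+1}=\Pi G+(G-JG)+\sum_{\kappa\in\mathcal K}JG_\kappa+\sum_{|\kappa|>K}JG_\kappa .
\]
If $\zeta\in\tilde\D$, then $\zeta^\Lambda+t\zeta^\perp\in\D(\rho_*)$ for $|t|\leq\rho_*/(2\tilde\rho)$. So \eqref{after} and Cauchy's estimate in $t$ give
\[
\sup_{\tilde\D}|(P_{n+1})_\kappa|\leq\tilde b_\kappa:=C\rho^2\beta_\kappa\Big(\rho^{3B}+(\tilde\rho/\rho)^3+\mathbf 1_{\kappa\in\mathcal K}+\mathbf 1_{|\kappa|>K}\Big),\qquad\kappa\in\Z^\Lambda .
\]
Use \eqref{beta}, \eqref{good} and $e^{-(\alpha_n-\alpha_{n+1})K}=\rho^{3B}$. We get
\[
\Big(\sum_\kappa\big(\tilde b_\kappa e^{\alpha_{n+1}|\kappa|}\big)^p\Big)^{1/p}\leq C\big(\rho^{3B}+\tilde\rho^3\rho^{-1/2}\big)\leq C(\rho')^{2.6}.
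\]

Now open the modes of $\Lambda_{n+1}\setminus\Lambda_n$. By Lemma \ref{le33}, the components of $P_{n+1}$ on $\D_{n+1}$ are bounded by
\[
(\rho')^2b'_{(\kappa,\kappa')}:=\tilde b_\kappa\big(2(\rho')^{0.1}\big)^{|\kappa'|}.
\]
Put $x=(2e^2(\rho')^{0.1})^p$. By \eqref{sizes}, $x|\Lambda_{n+1}|$ is small. Hence
\[
\sum_{\kappa'}x^{|\kappa'|}\leq\Big(\frac{1+x}{1-x}\Big)^{|\Lambda_{n+1}|}\leq2 .
\]
Therefore $|b'|_{n+1}\leq C(\rho')^{0.6}\leq(\rho')^{1/2}$. The sequence $b'$ depends only on $\cC'$, so (d) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th21}]
On every cell of stage $0$, take $\Phi_0=\mathrm{id}$, $Z_0=0$ and $P_0=P$. Conditions (a)--(c) are clear. On the ball of radius $\rho_0^{0.9}$ we have $|P|\leq C\rho_0^{2.7}$, and $\|c_0\|\leq\rho_0$ by \eqref{tail}. Apply Lemma \ref{le33} with $\Lambda=\emptyset$ and $\Lambda'=\Lambda_0$. As in the last part of the preceding proof, this gives (d).

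Let $\mathscr G$ be the set of $V$ whose cells at all stages $n\geq1$ are good. By \eqref{markov},
\[
\Prob(\mathscr V\setminus\mathscr G)\leq\sum_{n\geq0}\rho_n^{Bp}\leq\eps^\gamma .
\]

Fix $V\in\mathscr G$. By \eqref{incr}, the points $\zeta_n$ and $c_n$ converge in $\ell^1$ to a real point $\zeta_\infty$, with $\|\zeta_\infty\|_{s,q}\leq2\eps$. Also $\omega^n$ converges uniformly to a vector $\omega$. More precisely,
\[
\|\zeta_\infty-c_n\|<\rho_n,\qquad\|\omega-\omega^n\|_{\ell^\infty}\leq C\rho_n^{1/2}.
\]
Hence $\mathcal T\subset\D_n$ for all $n$. By (a) and \eqref{incr}, the maps $\Phi_n$ converge uniformly on $\mathcal T$ to a map $\Phi$. Since $\eta_n\leq2\rho_0^{0.24}\leq\frac13\eps^{1/5}$, passing to the limit in (a) and (c) gives (i) and the estimate in (iii).

The maps $\Phi_n$ are uniformly Lipschitz. So the curves $\Phi_n(R_{\theta-t\omega^n}c_n)$ converge in $\ell^1$ to $\Phi(R_{\theta-t\omega}\zeta_\infty)$, locally uniformly in $t$. By Lemma \ref{le34}, they solve the equation with errors tending to zero. Passing to the limit in Duhamel's formula proves (ii).

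Finally, fix a nonzero integer vector $\kappa$ with finite support. For large $n$, it belongs to $\Z^{\Lambda_n}$ and satisfies $|\kappa|\leq K_n$. Moreover, for large $n$, the relation $\kappa\cdot\omega=0$ implies $\mathfrak d_\kappa<\delta_n$ at stage $n$. By Lemma \ref{le36}, this event has probability at most $\rho_n^{5Bp}$, which tends to $0$. There are countably many $\kappa$. Removing a null set from $\mathscr G$ therefore gives rational independence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co21}]
The solution is $\zeta(t)=\Phi(R_{-t\omega}\zeta_\infty)$. Rotations preserve the moduli of the components, so \eqref{actions} follows from \eqref{close}.

The map $\theta\mapsto\Phi(R_\theta\zeta_\infty)$ is continuous from the compact group $\T^{\Z^d}$ into $\ell^1$, and it is bounded in $\ell^q_s$. By interpolation, it is continuous into $\ell^q_{s'}$ for $s'<s$. Its restriction to a one-parameter subgroup is therefore almost periodic.
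\end{proof}

\section{Applications}\label{sec4}

We apply Theorem \ref{th21} to two equations. We use the norm $\|u\|_{H^s}^2=\sum\jb j^{2s}|u_j|^2$, and $s_*,\gamma$ are given by \eqref{const}.

\subsection{Nonlinear Schr\"odinger equation in high dimension}

Consider \eqref{nls} with $g=\pa_{\bar u}G$. We assume that $G(u,\bar u)$ is holomorphic near $0\in\mathbb C^2$, is real when $\bar u$ is the conjugate of $u$, and vanishes to order three at the origin. This includes $g=\pm|u|^{2k}u$ for every integer $k\geq1$. Gauge invariance is not required.

\begin{theorem}\label{th41}
Let $d\geq2$, $m>0$ and $s\geq s_*$. There is $\eps_*>0$ such that the following holds for every $u_0$ with $\eps=\|u_0\|_{H^s}\leq\eps_*$. For all $V$ outside a set of probability at most $2\eps^\gamma$, the solution of \eqref{nls} with $u(0)=u_0$ is global. It is almost periodic in $H^{s'}$ for every $s'<s$, and for all $t\in\R$,
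\[
\|u(t)\|_{H^s}\leq2\eps,\qquad\sum_{j\in\Z^d}\jb j^{2s}\big||u_j(t)|^2-|u_j(0)|^2\big|\leq9\eps^{11/5}.
\]
\end{theorem}

We now fix the potential and let the datum vary. Call $u_0$ \emph{stable for $V$} if $\|u_0\|_{H^s}\leq\eps_*$ and its solution is global, bounded by $2\|u_0\|_{H^s}$ in $H^s$, and almost periodic in $H^{s-1}$.

\begin{corollary}\label{co41}
Let $\mathfrak m$ be any Borel probability measure on $H^s$, for instance a Gaussian measure. For almost every $V$ and $\mathfrak m$-almost every $w$:
\begin{enumerate}[(i)]
\item $2^{-n}w$ is stable for $V$ for all large $n$;
\item as $t\to0$, the set of $\eps\in(0,t)$ for which $\eps w$ is not stable for $V$ has Lebesgue measure $O(t^{1+\gamma/2})$.
\end{enumerate}
In particular, for almost every $V$, $\mathfrak m\{w:2^{-n}w\text{ is stable for }V\}\to1$ as $n\to\infty$.
\end{corollary}

With $q=\infty$ the same theorem describes the tori mode by mode.

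\begin{corollary}\label{co42}
Let $s\geq s_*$. For almost every $V$ and all sufficiently small $\eps=2^{-n}$, the solution of \eqref{nls} with datum $\eps\sum_j\jb j^{-s}e^{\ii j\cdot x}$ is dense in an invariant torus of full dimension. On this torus,
\[
\tfrac12\eps\jb j^{-s}\leq|u_j|\leq2\eps\jb j^{-s}\qquad\text{for all }j\in\Z^d .
\]
\end{corollary}

We first check the abstract assumptions.

\begin{lemma}\label{le41}
The function $P=(2\pi)^{-d}\int_{\T^d}G(u,\bar u)\,dx$, where $u=\sum z_je^{\ii j\cdot x}$ and $\bar u=\sum\bar z_je^{-\ii j\cdot x}$, satisfies (H1) and (H2).
\end{lemma}

\begin{proof}
We have $\|u\|_{L^\infty}+\|\bar u\|_{L^\infty}\leq\|\zeta\|$, which gives (H1). The matrix $(\pa_{\bar z_j}\pa_{z_k}P)$ is the multiplication by $W=(\pa_u\pa_{\bar u}G)(u,\bar u)$, and this function is real at real points. So (H2) holds with $S=0$, by the chain rule and $\|\nabla u\|_{L^\infty}\leq\|\zeta\|_{1,1}$.
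\end{proof}

\begin{proof}[Proof of Theorem \ref{th41}]
Apply Corollary \ref{co21} with $q=2$, noting that $\|\zeta\|_{s,2}=\sqrt2\|u\|_{H^s}$ at real points. It gives
\[
\sum_j\jb j^{2s}\big(|u_j(t)|-|u_j(0)|\big)^2\leq9\eps^{12/5}.
\]
The estimate for the actions follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co41}]
The set of pairs $(V,u_0)$ with $u_0$ stable for $V$ is Borel. Indeed, global existence with the stated bound is a closed condition, by continuous dependence in $\ell^1$ and lower semicontinuity of the $H^s$ norm. Almost periodicity can be tested with rational times and rational almost periods.

Fix $w$. By Theorem \ref{th41}, for small $\eps$ the probability that $\eps w$ is not stable is at most $2(\eps\|w\|_{H^s})^\gamma$. The Borel--Cantelli lemma gives (i) for almost every $V$. Similarly, the integral of $\eps^{-1-\gamma/2}$ over the unstable values of $\eps\in(0,1)$ has finite expectation. So it is finite almost surely, which gives (ii). Fubini's theorem concludes the proof.
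\end{proof}

\begin{proof}[Proof of Corollary \ref{co42}]
Apply Theorem \ref{th21} with $q=\infty$, and then the Borel--Cantelli lemma. By \eqref{close}, no component of $\zeta_\infty$ vanishes, and the two-sided bound holds on $\Phi(\mathcal T)$. Now use Remark \ref{re21}.
\end{proof}

\subsection{Hartree equation in high dimension}

Let $\mathcal W$ be a real even Fourier multiplier with $|\mathcal W_j|\leq C\jb j^{-1}$, and consider
\begin{equation}\label{hartree}
\ii\pa_tu=-\Delta u+V*u+\mathcal W(|u|^2)\,u,\qquad x\in\T^d .
\end{equation}
The Schr\"odinger--Poisson equation is the case $\mathcal W_j=\pm|j|^{-2}$ for $j\neq0$, with $\mathcal W_0=0$.

\begin{theorem}\label{th42}
Theorem \ref{th41} and Corollaries \ref{co41} and \ref{co42} hold for \eqref{hartree}.
\end{theorem}

\begin{proof}
Here $P=\frac12(2\pi)^{-d}\int u\bar u\,\mathcal W(u\bar u)\,dx$, and (H1) holds because $\ell^1$ is a convolution algebra. In (H2) take $W=\mathcal W(|u|^2)$ and $Sf=u\,\mathcal W(\bar uf)$. The conditions on $W$ are clear.

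To bound $Sf^{\geq M}$, split $\bar u=\bar u^{<M/2}+\bar u^{\geq M/2}$. The product $\bar u^{<M/2}f^{\geq M}$ has only frequencies with $\jb j\geq M/2$, where $|\mathcal W_j|\leq C/M$. For the other part, $\|\bar u^{\geq M/2}\|_{L^\infty}\leq2\|\zeta\|_{1,1}/M$. Thus (H2) holds, and the preceding proofs apply unchanged.
\end{proof}

\appendix
\setcounter{lemma}{0}
\renewcommand{\thelemma}{\arabic{lemma}}
\section*{Appendix}

\begin{lemma}\label{le1}
Let $q\in\{2,\infty\}$ and $s\geq d+1$.
\begin{enumerate}[(i)]
\item For $M\geq1$, one has $\|\zeta^{\geq M}\|\leq CM^{d+1-s}\|\zeta\|_{s,q}$.
\item Suppose that $\|x\|_{0,q}\leq a$, and that $\|x^{\geq KM}\|_{0,q}\leq b\|\zeta^{\geq M}\|_{0,q}$ for all $M\geq N$. Then
\[
\|x\|_{s,q}\leq K^s\big(aN^s+b\|\zeta\|_{s,q}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $|\zeta_{(\sigma,j)}|\leq\jb j^{-s}\|\zeta\|_{s,q}$ and $\sum\jb j^{-d-1}<\infty$. For (ii), use the identities
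\[
\|x\|_{s,2}^2=\int_0^\infty2sM^{2s-1}\|x^{\geq M}\|_{0,2}^2\,dM,\qquad\|x\|_{s,\infty}=\sup_{M>0}M^s\|x^{\geq M}\|_{0,\infty}.
\]
Replace $M$ by $KM$, and treat $M<N$ and $M\geq N$ separately.
\end{proof}

\begin{lemma}\label{le2}
Let $\mathcal Q\subset\R^k$ be a box whose sides have length at least $l$, and let $e\in\{\pm1\}^k$. Let $\mathcal A\subset\mathcal Q$ be measurable. If $\{t:x+te\in\mathcal A\}$ has measure at most $t_0$ for every $x$, then $|\mathcal A|\leq kt_0|\mathcal Q|/l$.
\end{lemma}

\begin{proof}
Every point of $\mathcal Q$ has the form $x+te$, with $x$ in one of the $k$ faces through which $e$ enters the box. Each of these faces has area at most $|\mathcal Q|/l$, and the map $(x,t)\mapsto x+te$ has Jacobian $1$.
\end{proof}

\begin{lemma}\label{le3}
Let $1\leq L_0\leq\dots\leq L_{2d+1}$ and $\mathcal J\subset\Z^d$. There are subsets $\mathcal J_0,\dots,\mathcal J_{2d}$ of $\mathcal J$, with $|\mathcal J_i|\leq CL_i^{d(d+1)}$, having the following property. For any $j,j'\in\mathcal J$ there are $i$ and $\tilde j,\tilde j'\in\mathcal J_i$ such that
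\[
\big(\tilde j=j\ \text{ or }\ \tilde j\sim_{L_{i+1}}j\big)\qquad\text{and}\qquad\big(\tilde j'=j'\ \text{ or }\ \tilde j'\sim_{L_{i+1}}j'\big).
\]
\end{lemma}

\begin{proof}
Let $M_i(j)$ be the real span of the $k\in\Z^d$ with $|k|\leq L_i$ and $|k\cdot j|\leq L_i$. These spaces increase with $i$.

When $M_i(j)=M_{i+1}(j)$, define the \emph{$i$-type} of $j$ to be this space together with the orthogonal projection of $j$ onto it. A type is determined by at most $d$ integer vectors $k$ with $|k|\leq L_i$, and by the integers $k\cdot j\in[-L_i,L_i]$. So there are at most $CL_i^{d(d+1)}$ types. Let $\mathcal J_i$ contain one element of $\mathcal J$ of each $i$-type that occurs in $\mathcal J$.

Suppose that $j$ and $\tilde j$ have the same $i$-type, with space $M$. If $M=\R^d$, then $j=\tilde j$. Otherwise, let $|k|\leq L_{i+1}$. If $k\in M$, then $k\cdot j=k\cdot\tilde j$. If $k\notin M$, then $|k\cdot j|,|k\cdot\tilde j|>L_{i+1}$. Some coordinate vector lies outside $M$, so $|j|,|\tilde j|>L_{i+1}$. Thus $j\sim_{L_{i+1}}\tilde j$.

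Finally, $\dim M_i(j)+\dim M_i(j')$ is nondecreasing in $i$ and lies between $0$ and $2d$. So it takes the same value at $i$ and $i+1$ for some $i\leq2d$. For this $i$, both $j$ and $j'$ have an $i$-type.
\end{proof}

\end{document}
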